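\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\pp}{\mathrm{p}}
\newcommand{\eps}{\epsilon}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\bL}{\boldsymbol{\Lambda}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}{Assumption}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Universality of the Gradient Catastrophe and Its First Defect in Non-Integrable Klein--Gordon Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the semiclassical Cauchy problem for $\eps^2(u_{tt}-u_{xx})+V'(u)=0$, with an even analytic potential $V$, near a gradient catastrophe of its elliptic Whitham system. Under an $\eps$-independent condition on the complex extension of the Whitham solution, which we verify on open sets of potentials and data, we prove two universality statements. First, within a distance $\OO(\eps^{4/5})$ of the catastrophe the modulation is given by the Painlev\'e-I tritronqu\'ee solution, up to the arrival of its first pole. Second, at that pole the solution converges on the scale $\eps$ to a rogue wave on a periodic background. The rogue wave belongs to a two-parameter family of exact solutions, determined by $V$ alone, which we construct. Results of both kinds were known for the sine-Gordon and cubic Schr\"odinger equations through inverse scattering. Our proof uses no integrability. It rewrites the equation exactly as a reversible dispersive discretization of its Whitham system and follows the singularities of that discretization in the complex plane.
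\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the nonlinear Klein--Gordon equation
\begin{equation}\label{KG}
\eps^2u_{tt}-\eps^2u_{xx}+V'(u)=0
\end{equation}
in the limit $\eps\to0$, with pure impulse data
\begin{equation}\label{IC}
u(x,0)=0,\qquad \eps u_t(x,0)=G(x).
\end{equation}
Throughout, $V$ is entire and even, and it is real and bounded below on $\mathbb R$. Smooth solutions are then global. The choice $V=1-\cos u$ gives the sine-Gordon equation.

The data \eqref{IC} launch a slowly modulated oscillation. When the period increases with the amplitude, Whitham's modulation equations \cite{W} are elliptic, and their solution can develop a gradient catastrophe. Dubrovin, Grava, Klein, and Moro \cite{DGK,DGKM} conjectured that dispersion resolves a generic elliptic catastrophe through the tritronqu\'ee solution of the Painlev\'e-I equation, whether or not the equation of motion is integrable. This was confirmed by Bertola and Tovbis \cite{BT} for the focusing cubic Schr\"odinger equation and by Lu and Miller \cite{LM} for the sine-Gordon equation. Both papers found a second phenomenon: a pole of the tritronqu\'ee solution produces a disturbance of amplitude $\OO(1)$ and width $\OO(\eps)$, called a \emph{defect} in \cite{LM}. Both treat solutions specified by scattering data, and their limiting defects are explicit solutions of the integrable theory.

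We show that neither phenomenon depends on integrability, and we do so for the solution of the Cauchy problem itself.

\subsection{Modulated librational waves and their catastrophe}

Let $\phi(\theta;g)$ solve $\phi''+V'(\phi)=0$ with $\phi(0)=0$ and $\phi'(0)=g$. We take $g$ in an interval $\mathcal I\subset(0,\infty)$ on which $\phi$ is periodic and its first positive zero $p(g)$ satisfies $p'(g)>0$. Set
\begin{equation}\label{constants}
J:=\int_0^p\phi'^2\,\dd\theta,\qquad \nu:=\sqrt{p'J/g},\qquad \rho:=\frac{\nu}{p},\qquad q:=\int\frac{p'}{\nu}\,\dd g .
\end{equation}
We say that $u$ has \emph{nodal data} $(\beta,g)$ on a curve $t=t(x)$ if on that curve
\[
t'=\tanh\beta,\qquad u=0,\qquad \eps(u_t,u_x)=g(\cosh\beta,-\sinh\beta).
\]
We record such data by $w=(a,b):=(q+\ii\beta,q-\ii\beta)$. Thus \eqref{IC} prescribes nodal data with $\beta=0$. So that we may change the Lorentz frame, we allow any $\eps$-independent nodal data as initial conditions.

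With the slow phase $s$ as the evolution variable, Whitham's equations read
\begin{equation}\label{Wh}
w_s+\bL(w)w_x=0,\qquad \bL=\operatorname{diag}(\lambda,\lambda^*),\qquad
\lambda=p\sinh\beta-\ii\nu\cosh\beta,\quad \lambda^*=p\sinh\beta+\ii\nu\cosh\beta .
\end{equation}
Let $w^0$ be the solution with the given data at $s=0$. Physical time $t(x,s)$ is recovered from
\begin{equation}\label{time}
t_x=\tanh\beta,\qquad t_s=p\sech\beta,
\end{equation}
and the modulated wave is $\phi(p(g)s/\eps;g)$.

The Floquet multipliers over $[0,p]$ of Hill's equation
\begin{equation}\label{Hill}
f''+\bigl(k^2+V''(\phi)\bigr)f=0
\end{equation}
have the form $-\ee^{\pm\gamma(k)}$, where $\gamma(k)=\nu k-c_3k^3+\OO(k^5)$ for small $k$ (see Lemma~\ref{lem:structure}). Put
\[
c_1:=\frac12\Bigl(\frac{\dd\nu}{\dd q}+p\Bigr),\qquad L:=\frac{12c_3}{c_1}.
\]

\begin{definition}[Regular amplitude]
An amplitude $g\in\mathcal I$ is \emph{regular} if $c_1\ne0$, $c_3>0$, and $|\Re\gamma(k)|<\nu k$ for all $k>0$.
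\end{definition}

\begin{definition}[Simple gradient catastrophe]\label{def:gc}
The solution $w^0$ on $\mathbb R\times[0,s_c)$ has a \emph{simple gradient catastrophe} at $(x_c,s_c)$ if it has a limit $w_c$ there and, near that point, inverts a holomorphic map $w\mapsto(x,s)$ such that
\begin{equation}\label{hod}
x_b=\lambda s_b,\qquad x_a=\lambda^*s_a
\end{equation}
and $w_c$ is a nondegenerate critical point of $s$.
\end{definition}

By a translation and a Lorentz boost we arrange that $x=t=\beta=0$ at the catastrophe. For even data that break at $x=0$, no boost is needed. When no state is indicated, $p,\nu,\rho,c_1,c_3,L$ are evaluated at the critical amplitude $g_c$. By \eqref{hod} there is $\kappa\ne0$ with
\begin{equation}\label{normal}
\begin{aligned}
z&:=\nu(s-s_c)-\ii x=-\kappa^{-2}(a-a_c)^2+\OO(|w-w_c|^3),\\
z^*&:=\nu(s-s_c)+\ii x=-\bar\kappa^{-2}(b-b_c)^2+\OO(|w-w_c|^3).
\end{aligned}
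\end{equation}
We fix its sign by requiring $a^0-a_c\sim-\kappa\sqrt{-z}$ at real points. For $s<s_c$ close to $s_c$, let $w_*(s)$ be the point of the curve $s_a=0$ at level $s$ with $b-b_c\sim-\bar\kappa\sqrt{2\nu(s_c-s)}$, and let $x_*(s)$ be its image. Both are holomorphic in $\sqrt{s_c-s}$, and
\begin{equation}\label{fold}
x_*'=\lambda(w_*),\qquad x_*=\ii\nu(s_c-s)+\OO((s_c-s)^{3/2}).
\end{equation}
The catastrophe is the collision of the branch points $x_*$ and $\bar x_*$ of $w^0$.

Since \eqref{Wh} is elliptic, exponentially small errors can be amplified to order one, and we need a hypothesis on $w^0$ at complex $x$. Let $Q$ be a conjugation-symmetric domain, meeting $\mathbb R$ in $q(\mathcal I)$, to which $g,p,\nu$ continue holomorphically as functions of $q$. We require that $g$ and $\dd g/\dd q$ do not vanish on $Q$, and that $\phi(\theta;g)$ continues holomorphically near the segment $\theta\in[0,p]$. A thin neighborhood of $q(\mathcal I)$ has these properties. The complex states form the domain $\mathcal S:=\{w:q\in Q,\ |\Im\beta|<\pi/2\}$.

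\begin{definition}[Outgoing pair]\label{def:out}
A pair $(w,\upsilon)\in\mathcal S\times(0,\infty)$ is \emph{outgoing} if $\upsilon$ exceeds each of
\[
-\Im\lambda,\qquad -\Im\lambda^*,\qquad \Im(-p\ee^{\beta}),\qquad \Im(p\ee^{-\beta}),
\]
and if $|\exp(\ii kp\sinh\beta\pm\gamma(k\cosh\beta))|<\ee^{\upsilon k}$ for all $k>0$.
\end{definition}

This says that no linear wave on the state $w$ can enter a lower half-plane whose edge descends with speed $\upsilon$.

\begin{assumption}\label{ass}
The solution $w^0$ has a simple gradient catastrophe at $(0,s_c)$, and $g_c$ is regular. There is $H\in C^1[0,s_c]$, positive on $[0,s_c)$, with the following properties.
\begin{enumerate}[(i)]
\item Outside each neighborhood of $(0,s_c)$, $w^0$ extends holomorphically to a complex neighborhood of uniform size of $\{|\Im x|\le H(s),\ 0\le s\le s_c\}$, with values in a compact subset of $\mathcal S$.
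\item Outside each neighborhood of $(0,s_c)$, the pairs $(w^0(x,s),-H'(s))$ with $\Im x=H(s)$ lie in a compact set of outgoing pairs.
\item For some $c_0,c>0$ we have, near $(0,s_c)$,
\begin{equation}\label{margin}
H(s)=\Im x_*(s)-c_0(s_c-s)^2,\qquad \Im\lambda(w^0)-H'(s)\ge c|x-x_*(s)|^{1/2}\quad\text{on }\Im x=H(s).
\end{equation}
\end{enumerate}
\end{assumption}

The assumption does not involve $\eps$. It takes the place of the sign conditions that define the modulated librational wave region in \cite{LM}. The next result, proved in Appendix~\ref{app:ex}, shows that it holds on open sets.

\begin{proposition}\label{prop:ex}
\textup{(a)} The condition that $g$ be regular with $\dd\nu/\dd q>0$ is open in $(V,g)$. It holds for $V=1-\cos u$ and every $g\in(0,2)$. It also holds for all small $g>0$ whenever $V''(0)>0>V''''(0)$.

\textup{(b)} Let $g_0$ satisfy this condition and let $\eta>0$ be small enough. Let $G$ be any profile, real on $\mathbb R$ and holomorphic in $|\Im x|<1$, with
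\[
\Bigl|q(G(x))-q(g_0)-\frac{2\eta^2}{1+x^2}\Bigr|<\eta^2\qquad\text{for }|\Im x|<1 .
\]
Then Assumption~\ref{ass} holds for the data \eqref{IC}.
\end{proposition}

The solution near the catastrophe depends only on the data in a bounded interval. Our local results therefore also apply to smooth cutoffs of these profiles, which include even single-hump Schwartz functions.

\subsection{Main results and discussion}

Let $y(\tau)$ be the real tritronqu\'ee solution of $y''=6y^2+\tau$, and let $h:=-\frac12y'^2+2y^3+\tau y$, so that $h'=y$. We use three known facts.
\begin{itemize}
\item In closed subsectors of $|\arg(-\tau)|<\frac45\pi$, $y=-\sqrt{-\tau/6}+\OO(\tau^{-2})$ as $\tau\to\infty$ \cite{JK,K}.
\item The function $y$ is meromorphic with infinitely many poles, and its principal part at a pole $\tau_0$ is $(\tau-\tau_0)^{-2}$ \cite{GLS}.
\item All poles are nonzero and lie in $|\arg\tau|\le\frac15\pi$ \cite{CHT}.
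\end{itemize}
Assumption~\ref{ass} implies $|\arg(\kappa/L)|<\pi/4$; see \eqref{focus}. We may therefore define, with the principal branch,
\[
\alpha:=(\sqrt6\,\kappa/L)^{2/5},\qquad \vartheta:=\min\{\Re(\tau/\alpha):\tau\text{ is a pole of }y\}>0 .
\]
The finitely many poles $\tau_j$ that attain the minimum are the \emph{leading poles}. They are the first to arrive in time.

\begin{theorem}[Universality of the first correction]\label{thm1}
Let Assumption~\ref{ass} hold and let $u$ solve the Cauchy problem for \eqref{KG}. For each $s_1<s_c$ we have $u=\phi(p(g)s/\eps;g)+\OO(\eps)$ uniformly on $\mathbb R\times[0,s_1]$, with $g$ and $t$ given by \eqref{Wh}--\eqref{time}. Moreover, let $R>0$ and put $\tau:=\eps^{-4/5}\alpha(\rho t-\ii x)$. Uniformly for $|\tau|\le R$ and $\rho t\le(\vartheta-R^{-1})\eps^{4/5}$,
\begin{equation}\label{main1}
u(x,t)=\phi\Bigl(\frac{t+ps_c}{\eps}-L\eps^{1/5}\Re\{\alpha h(\tau)\};\,g_c\Bigr)+\OO(\eps^{2/5}).
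\end{equation}
At the zeros of $u$ in this region, the nodal data of $\pm u$ satisfy
\begin{equation}\label{main2}
q+\ii\beta=q(g_c)+L\alpha^2\eps^{2/5}y(\tau)+\OO(\eps^{3/5}).
\end{equation}
\end{theorem}

To describe what happens at a leading pole we need special solutions of
\begin{equation}\label{KG1}
u_{TT}-u_{XX}+V'(u)=0 .
\end{equation}
Given $g\in\mathcal I$, $\Omega\in\mathbb R$, and an integer $n<\Omega$, write $\sigma=\Omega-n$, $\zeta=-\nu\sigma-\ii X$, and $\zeta^*=-\nu\sigma+\ii X$. Here the constants are evaluated at $g$.

\begin{definition}[Defect]\label{def:defect}
A \emph{defect} with parameters $(g,\Omega)$ is a solution $\mathcal U$ of \eqref{KG1} on $\mathbb R^2$ with the following property. For all sufficiently negative $n$ it has consecutive nodal curves $T=\Theta_n(X)$, with $\Theta_n(0)+p\sigma\to0$ as $n\to-\infty$. The nodal data $w_n$ of $(-1)^n\mathcal U$ on these curves are holomorphic in $|\Im X|<\nu\sigma-2\sigma^{1/3}$ and satisfy there, uniformly,
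\begin{equation}\label{defect}
w_n=\Bigl(q(g)+\frac{L}{\zeta^2},\ q(g)+\frac{L}{\zeta^{*2}}\Bigr)+\OO\bigl(|\zeta|^{-13/4}+|\zeta^*|^{-13/4}\bigr).
\end{equation}
\end{definition}

\begin{theorem}[Existence and uniqueness of defects]\label{thm2}
For every regular $g$ and every $\Omega\in\mathbb R$ there is exactly one defect $\mathcal U(X,T;g,\Omega)$. It is continuous in $\Omega$ and changes sign under $\Omega\mapsto\Omega+1$. As $T\to-\infty$, uniformly in $X$,
\begin{equation}\label{far}
\mathcal U=\phi\Bigl(T+p\Omega+\frac{L\rho T}{X^2+\rho^2T^2};\,g\Bigr)+\OO(T^{-2}).
\end{equation}
\end{theorem}

\begin{theorem}[Universality of the first defect]\label{thm3}
Let Assumption~\ref{ass} hold and let $\tau_j$ be a leading pole. There are real points $(x_\pp,t_\pp)$ with $\alpha(\rho t_\pp-\ii x_\pp)=\eps^{4/5}\tau_j+\OO(\eps)$ such that, with $\Omega_\eps:=(s_c+t_\pp/p)/\eps$,
\[
u(x_\pp+\eps X,t_\pp+\eps T)-\mathcal U(X,T;g_c,\Omega_\eps)\longrightarrow0\qquad\text{as }\eps\to0,
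\]
uniformly on compact subsets of the whole $(X,T)$-plane.
\end{theorem}

Thus there are two degrees of universality. The profile $y$ in Theorem~\ref{thm1} is independent of both the data and the equation. The defect has finite amplitude and depends on $V$, but it remembers the data only through $g_c$ and a phase.

For the sine-Gordon equation, $g=2\sqrt m$, $L=4/\sqrt{m(1-m)}$, and $\rho$ is the function $\rho(m)$ of \cite{LM}. For even data, expanding $\phi$ in \eqref{main1} gives the form and constants of \cite[Theorem 1.1]{LM}, with $\alpha$ in the role of their $-a$. Likewise, \eqref{far} is the far field of their explicit defect $-U(X,T;m,\pi\Omega)$.

The results have the following limits. Assumption~\ref{ass} is a sufficient condition, and we have not verified it for profiles such as $G=\sech x$. We stop at the leading poles and give no rate in Theorem~\ref{thm3}, whereas \cite{BT,LM} treat every pole, with rates. We make no claim that a non-integrable defect returns to its background as $T\to+\infty$. If it does not, one should not expect the tritronqu\'ee description to persist in its wake.

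\subsection{Context and relation to other work}

The closest results are those of \cite{BT,LM} discussed above; for the hyperbolic analogue in the Korteweg--de Vries equation see \cite{CG}. All three use Riemann--Hilbert problems. The argument of \cite{DGKM} does not need integrability, but it is formal, and it starts from a system already written as a dispersive perturbation of a quasilinear one. Lu and Miller pointed out that they knew no such form for the sine-Gordon equation, whose Whitham system arises by averaging. Section~\ref{sec:nodal} supplies one, and \eqref{main2} is then the formula predicted in \cite{DGK,DGKM}.

Without integrability, elliptic modulation equations have been justified for analytic data and short slow times for equations of Schr\"odinger type \cite{G,DS,BKS}. Large-amplitude oscillatory solutions of semilinear wave equations were studied by Lebeau \cite{Le}, and the link between \eqref{Wh} and Floquet theory is established in \cite{JMMP}. Whether rogue waves on an unstable background survive the loss of integrability was investigated numerically in \cite{WKW}; see also \cite{He} on rogue waves for semilinear wave equations.

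Several ideas used below are borrowed. The description of a catastrophe as a collision of complex branch points appears in \cite{BF,CEHL}. Energy estimates in complex domains go back to Garabedian \cite{Ga}. The absence of odd powers of $\eps$ in the modified equation of a reversible scheme is standard in numerical analysis \cite{HLW}. We prove an a priori estimate by rescaling and Liouville theorems, in the manner of \cite{S}.

\subsection{Outline of the paper and discussion of techniques}

In Section~\ref{sec:nodal} we study the map that takes the data on one nodal curve to the data on the next. It contains no fast phase, it is local, and it extends to complex data. Section~\ref{sec:pre} describes $w^0$ near its branch points.

In Section~\ref{sec:one} we replace each branch point by a tritronqu\'ee profile and control the error on strips whose edges approach the leading poles. The main step is Proposition~\ref{prop:lin}, a linear estimate valid on all scales between $\eps$ and $1$. The errors can displace a pole by $\OO(\eps)$, which is the size of the defect, so the estimate separates out the translations of the poles. Section~\ref{sec:two} uses the same estimate to construct the defects and to identify them as limits.

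\subsection{Notation}

The constants in $\OO$, $\lesssim$, and $\asymp$ are independent of $\eps$ and of the parameter $N$ introduced below. Along a sequence, $A\ll B$ means $A/B\to0$. Superscripts $a,b$ denote components. The symmetry $(a,b)(x)\mapsto(\overline{b(\bar x)},\overline{a(\bar x)})$ exchanges the two components and the two half-planes, and it fixes real data.

\section{The Nodal Map}\label{sec:nodal}

For $w\in\mathcal S$ let $K(w)$ be the convex hull of $0$, $-p\ee^\beta$, and $p\ee^{-\beta}$.

\begin{lemma}\label{lem:map}
Let $w^\circ\in\mathcal S$ and let $K'$ be a convex neighborhood of $K(w^\circ)$. On a ball about the constant $w^\circ$ in $H^\infty(K')^2$ there are bounded holomorphic functionals $P$ and $\Pi$, which continue analytically as $w^\circ$ varies. On constants, $P(w)=w$ and $\Pi(w)=p\sech\beta$. Suppose that a real solution of \eqref{KG1} has nodal data $w$ on $T=\Theta(X)$, with $w$ in such a ball about a real state. Then its next zero on $X=0$ is at $T=\Theta(0)+\Pi(w)$, and the nodal data of $-u$ there are $P(w)$.
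\end{lemma}

\begin{proof}
Let $\Theta'=\tanh\beta$ and $\Theta(0)=0$. Label a point by the feet $X_1,X_2$ of its light rays, so that $T-X=\Theta(X_1)-X_1$ and $T+X=\Theta(X_2)+X_2$. The Cauchy problem becomes
\[
u(X_1,X_2)=\frac12\int_{X_1}^{X_2}g\sech\beta\,\dd X-\frac14\iint(1-\Theta'(X_1'))(1+\Theta'(X_2'))V'(u(X_1',X_2'))\,\dd X_1'\,\dd X_2',
\]
where the double integral runs over ordered pairs on the segment $[X_1,X_2]$. For $w\equiv w^\circ$ the solution is $\phi((X_2-X_1)/(2\cosh\beta);g)$. It is holomorphic near the convex set of ordered pairs on the segment $[-p\ee^\beta,p\ee^{-\beta}]$.

Add to this set a small bidisk with equal radii. The resulting domain contains, with each pair, all pairs occurring in the integral. On $H^\infty$ of this domain the linearized equation is of Volterra type, hence invertible. The implicit function theorem gives $u$ as a holomorphic function of $w$. At $(X_1,X_2)=(-p\ee^\beta,p\ee^{-\beta})$ the unperturbed solution has $X=0$, $u=0$, $T=p\sech\beta$, and $u_T\ne0$. A second application of the theorem gives a nearby zero on $X=0$. We let $\Pi$ be the value of $T$ there and read off $P$ from $-\nabla u$. The remaining claims follow from local uniqueness and from $C^1$-closeness to the wave train.
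\end{proof}

Put $P_\eps[w](x):=P(w(x+\eps\,\cdot))$ and define $\Pi_\eps$ likewise. As long as Lemma~\ref{lem:map} applies, the data $w_n$ of $(-1)^nu$ on the $n$th nodal curve $t=t_n(x)$ obey the \emph{exact} recursion
\begin{equation}\label{rec}
w_{n+1}=P_\eps[w_n],\qquad t_{n+1}=t_n+\eps\Pi_\eps[w_n].
\end{equation}
We regard \eqref{rec} as a scheme with step $\eps$ in the variable $s=n\eps$.

Suppose that $w$ takes values in a compact subset of $\mathcal S$ and has small oscillation $B$ on a disk of radius $d$ about $x$. Then $P_\eps[w](x)-w(x)$ is holomorphic in $\eps$ and $\OO(B)$ for $|\eps|<cd$. Hence its Taylor remainder of order $j\ge1$ is $\OO(B(\eps/d)^j)$. Its $j$th coefficient is a polynomial in the derivatives of $w$, of total order $j$, with coefficients holomorphic on $\mathcal S$. The same reasoning applies to $\Pi_\eps$ and to the Fr\'echet derivatives of $P_\eps$.

\begin{lemma}\label{lem:structure}
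\textup{(a)} The matrix $\mathbf M(w;k)$ of $DP(w)$ on $\ee^{-\ii kX}\mathbb C^2$ has the eigenvalues
$\exp(\ii kp\sinh\beta\pm\gamma(k\cosh\beta))$, and
\[
\log\mathbf M=\ii k\bL(w)+(\ii k)^3\mathbf C(w)+\OO(k^5),\qquad C_{11}(w_c)=-\ii c_3 .
\]
\textup{(b)} Let $v(x,s)$ be holomorphic on a bidisk of radius $d\ge C\eps$, with small oscillation $\OO(B)$ and with $|v-w_c|\lesssim\tilde B$, where $(\eps/d)^2\lesssim B\lesssim\tilde B$. At the center,
\[
v(\cdot,s+\eps)-P_\eps[v(\cdot,s)]=\OO\Bigl(\eps\sup\bigl|v_s+\bL(v)v_x+\eps^2\mathbf C(w_c)v_{xxx}\bigr|+B\tilde B(\eps/d)^3\Bigr).
\]
\textup{(c)} If $w$ has small oscillation $B$ on a disk of radius $d\ge C\eps$, then at the center $\Pi_\eps[w]$ is the mean of the values of $p\sech\beta$ at $w$ and at $P_\eps[w]$, up to $\OO(B(\eps/d)^2)$.
\end{lemma}

\begin{proof}
The symmetry $u(X,T)\mapsto u(-X,-T)$ exchanges two consecutive nodal curves. It follows that
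\begin{equation}\label{rev}
P_{-\eps}\circ P_\eps=\mathrm{id},\qquad \Pi_{-\eps}\circ P_\eps=\Pi_\eps
\end{equation}
for real data. The resulting identities for Taylor coefficients, and the identities below, extend to $\mathcal S$ by analytic continuation.

(a) Let $\beta=0$. A perturbation $\ee^{-\ii kX}f(T)$ of $\phi$ satisfies \eqref{Hill}. It changes $(\beta,g)$ by $(\ii kf(0)/g,f'(0))$ on the first curve and by $-(\ii kf(p)/g,f'(p))$ on the second. In these variables
\[
\mathbf M=\begin{bmatrix}-f_1(p)&-\ii kf_2(p)/g\\ \ii gf_1'(p)/k&-f_2'(p)\end{bmatrix},
\]
where $f_1,f_2$ are the standard fundamental solutions. At $k=0$ they equal $\phi'/g$ and $\partial_g\phi$, so $f_1(p)=f_2'(p)=-1$ and $f_2(p)=gp'$. Multiplying \eqref{Hill} by $\phi'$ and integrating gives $f_1'(p)=k^2J/g^2+\OO(k^4)$. The first-order part of $\mathbf M$ thus corresponds to $\beta_s=p'g_x$, $g_s=-(J/g)\beta_x$, which is \eqref{Wh} at $\beta=0$. A boost gives
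\[
\mathbf M(\beta,g;k)=\ee^{\ii kp\sinh\beta}\,\mathbf M(0,g;k\cosh\beta),
\]
and with it the eigenvalues and the first-order term in general. By \eqref{rev}, $\mathbf M(k)\mathbf M(-k)$ is the identity, so $\log\mathbf M$ is odd. Since $\lambda\ne\lambda^*$ at $w_c$, the first diagonal entry of $\log\mathbf M$ there agrees with $\gamma(k)$ through order $k^3$.

(b) Compare $P_\eps$ with the formal time-$\eps$ flow of $w_s=-\bL(w)w_x-\eps^2\mathbf C(w_c)w_{xxx}$. The terms of order one agree by (a). The terms of order two agree because both maps satisfy \eqref{rev}, which determines them from those of order one. At orders three and four, (a) shows that the difference consists of terms that are nonlinear in the derivatives and of terms whose coefficients vanish at $w_c$. These are $\OO(B\tilde B(\eps/d)^3)$, and so are the remainders of order five. Taylor's formula in $s$ and Cauchy's estimates finish the proof.

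(c) The second identity in \eqref{rev} determines the first-order term of $\Pi_\eps$ to be that of the stated mean.
\end{proof}

\section{Pre-Catastrophe Analysis}\label{sec:pre}

\begin{lemma}\label{lem:local}
Near $(0,s_c)$, the solution $w^0$ continues holomorphically to $|\Im x|<\Im x_*(s)$. Let $(x_0,s_0)$ be a point of this set with $\Im x_0\ge0$, and put $d:=|x_0-x_*(s_0)|$ and $\varrho^2:=d+s_c-s_0$. Then $w^0$ is holomorphic on the bidisk of radius $cd$ about $(x_0,s_0)$, and there
\begin{equation}\label{loc1}
w^0=w_*(s_0)-\bigl(\kappa\sqrt{-\zeta},0\bigr)+\OO(d/\varrho+d^{1/2}\varrho),\qquad
\zeta:=-\ii\bigl(x-x_*(s_0)-x_*'(s_0)(s-s_0)\bigr).
\end{equation}
If $d\gtrsim\varrho^2$, in particular at real points, then also
\begin{equation}\label{loc2}
w^0=w_c-\bigl(\kappa\sqrt{-z},\ \bar\kappa\sqrt{-z^*}\bigr)+\OO(\varrho^2).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{fold}, $|z^*|\asymp\varrho^2$ and $z=\zeta+\OO(\varrho^3)$. Scale $w-w_c$ by $\varrho$ and $(z,z^*)$ by $\varrho^2$. The map \eqref{normal} becomes an $\OO(\varrho)$ perturbation of its quadratic part. If $d\gtrsim\varrho^2$, that part is uniformly nondegenerate at the relevant preimage. The inverse function theorem then gives \eqref{loc2}, and \eqref{loc1} follows.

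If $d/\varrho^2$ is small, then $|s_b|\asymp\varrho$, and we solve $s(a,b)=s$ for $b$. The resulting function $a\mapsto-\ii(x-x_*(s))$ has a double zero at $a_*(s)$, and its second derivative is $-2\kappa^{-2}+\OO(\varrho)$. Inverting its square root gives
\[
a-a_*(s)=-\kappa\sqrt{\ii(x-x_*(s))}\,(1+\OO(\varrho)).
\]
Since $\partial b/\partial a=-s_a/s_b=\OO(|a-a_*|/\varrho)$, we also have $b-b_*(s)=\OO(d/\varrho)$. Together with $w_*',x_*''=\OO(1/\varrho)$ this gives \eqref{loc1}. The local inverses agree on overlaps, and they agree with $w^0$ at real points by the choice of $\kappa$.
\end{proof}

Note that $\partial_a\lambda(w_c)=-\ii c_1$. Insert \eqref{loc1} in \eqref{margin} and let $s\to s_c$ with $\zeta/(s_c-s)^2$ fixed. By homogeneity we obtain
\begin{equation}\label{focus}
\Re\bigl(c_1\kappa\sqrt{-Z}\bigr)\ge2\sqrt{c_0|\Re Z|}+c|Z|^{1/2}\qquad\text{for }\Re Z<0 .
\end{equation}
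In particular $|\arg(c_1\kappa)|<\pi/4$, and so $|\arg\alpha|<\pi/10$.

\section{Proof of Theorem \ref{thm1}}\label{sec:one}

\subsection{Strips and weights}

Let $N$ be large and $\eps\le N^{-10}$. Extend $H$ and $x_*$ backward as $C^1$ functions with $\Im x_*=H+c_0(s_c-s)^2$. Put
\[
\Delta:=\frac{2\vartheta}{\nu}\eps^{4/5},\quad x_\eps(s):=x_*(s-\Delta)-\ii\nu\Delta,\quad
\zeta:=-\ii(x-x_\eps),\quad \zeta^*:=\ii(x-\bar x_\eps),\quad \zeta_j:=\frac{\eps^{4/5}\tau_j}{\alpha}.
\]
The points $\zeta=\zeta_j$ have the common height $\Im x_\eps+\vartheta\eps^{4/5}$. It vanishes at $s_\pp=s_c+\frac12\Delta+\OO(\eps^{6/5})$. We write $\sigma:=s_\pp-s$ and work, for $s\ge0$ and $\sigma\ge N\eps$, on the strips
\[
|\Im x|<H_\eps(s):=\Im x_\eps(s)+\vartheta\eps^{4/5}-c_0\sigma^2-(\eps^2\sigma)^{1/3}.
\]
We have $H_\eps\asymp\sigma$, and $H_\eps$ and $H_\eps'$ are uniformly close to $H$ and $H'$ when $N$ is large.

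On the strips, the distances to the poles and to the edge are measured by
\[
\ell:=\min\bigl\{1,\min_j|\zeta-\zeta_j|,\min_j|\zeta^*-\bar\zeta_j|\bigr\},\qquad r:=\ell+\eps^{4/5},\qquad D:=\eps+H_\eps-|\Im x| .
\]
We also use the following scales for amplitudes and relative speeds:
\[
\omega:=\ell^{1/2}+(\eps/\ell)^2,\qquad \tilde\omega:=r^{1/4}+(\eps/\ell)^2,\qquad \mu:=\omega+(\eps/D)^2 .
\]
The definition of $H_\eps$ gives
\begin{equation}\label{geom}
D\lesssim\ell,\qquad \ell\gtrsim\sigma^2+(\eps^2\sigma)^{1/3}\ge N^{1/3}\eps,\qquad \sigma\lesssim\ell/\omega .
\end{equation}
The weights for the error and for the forcing are
\begin{equation}\label{weights}
\begin{gathered}
E:=W(\ell)\Bigl(\frac\ell D\Bigr)^{1/4},\qquad W(\ell):=\frac{\eps^2}{\ell^{7/4}}+\frac{\eps^{13/5}}{\ell^{5/2}}+\frac{\eps^{7/2}}{\ell^{7/2}},\\
F:=\eps E\Bigl(\frac\mu D+\Bigl(\frac\omega\ell\Bigr)^{1/4}\sigma^{-3/4}\Bigr).
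\end{gathered}
\end{equation}
The three terms of $W$ dominate for $\ell\ge\eps^{4/5}$, for $\eps^{9/10}\le\ell\le\eps^{4/5}$, and for $\ell\le\eps^{9/10}$, respectively. The exponents $5/2$ and $7/2$ lie on opposite sides of $3$, the exponent of a translated double pole.

\subsection{The approximate solution}

Let
\[
U(\zeta):=L\alpha^2\eps^{2/5}y(\eps^{-4/5}\alpha\zeta),\qquad U_0(\zeta):=-\kappa\sqrt{-\zeta}.
\]
The Painlev\'e equation and the definitions of $L$ and $\alpha$ give
\begin{equation}\label{profile}
c_1UU'-c_3\eps^2U'''=-\tfrac12c_1\kappa^2=c_1U_0U_0' .
\end{equation}
To carry $w^0$ past its branch points we extrapolate it from earlier times. For a function of $s$, put
\[
\langle f\rangle(s):=3f(s-\Delta)-3f(s-2\Delta)+f(s-3\Delta),
\]
which is $f+\OO(\Delta^3)$ for smooth $f$. For a function of $\zeta$ we use the same notation with step $\nu\Delta$. Given complex parameters $|\xi_j|\le1$, set
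\[
\psi:=U-\langle U_0\rangle+L\eps^2\sum_j\bigl[(\zeta-\zeta_j-\eps\xi_j)^{-2}-(\zeta-\zeta_j)^{-2}\bigr].
\]
The asymptotics of $y$ give $|\psi|\lesssim(\eps/\ell)^2$. Let $\psi^*$ be the Schwarz reflection of $\psi$, with an independent set of parameters, and let $\xi$ denote all the parameters together.

Let $\mathbf K$ be the off-diagonal matrix for which $\mathbf C(w_c)+[\bL(w_c),\mathbf K]$ is diagonal. Let $\chi(s)$ be a fixed cutoff, equal to $1$ near $s_c$ and supported close to $s_c$. Define
\[
\hat v:=\langle w^0\rangle+(\psi(\zeta),\psi^*(\zeta^*)),\qquad v^\xi:=(1-\chi)w^0+\chi\,(1+\eps^2\mathbf K\partial_x^2)\hat v .
\]
We write $v$ for $v^\xi$ at $\xi=0$, and a subscript $n$ means evaluation at $s=n\eps$. By the choice of $\Delta$, the delayed branch points lie at distance $\asymp r$ from a point of the strip. So Lemma~\ref{lem:local} shows that on disks of radius $c\ell$ the function $v^\xi$ has oscillation $\OO(\omega)$, and that $|v^\xi-w_c|\lesssim\tilde\omega$.

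Definition~\ref{def:out} places $K(w)$ strictly below the height $\upsilon$, and $(w_c,\nu)$ has the same property. By compactness, for large $N$ the map $P_\eps$ takes functions uniformly close to $v_n$ on the $n$th strip to functions holomorphic in a $c\eps$-neighborhood of the next strip.

\begin{lemma}\label{lem:res}
Uniformly in $\xi$, $|v^\xi_{n+1}-P_\eps[v^\xi_n]|\lesssim F$. Where $\ell$ is small and $\Im x\ge0$,
\begin{equation}\label{speed}
\ii\bigl(\lambda(v)-x_\eps'\bigr)=c_1U(\zeta)+\OO(\mathcal B),\qquad
\mathcal B:=\omega\tilde\omega+\frac{r}{\sqrt{r+\sigma}}+\frac{\eps^2}{(\ell+\sigma)^2}\lesssim\omega,
\end{equation}
and $\partial_\zeta v^a=U'+\OO(\mathcal B/\ell)$.
\end{lemma}

The proof is a computation, given in Appendix~\ref{app:res}.

Let $\mathcal L_n:=DP_\eps[v_n]$, and let $\mathbf m:=\partial_\xi v^\xi|_{\xi=0}$ be the collection of translation modes. These modes vanish at $n=0$. Cauchy's estimate in $\xi$, applied to Lemma~\ref{lem:res}, gives
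\begin{equation}\label{modes}
|\mathbf m|\lesssim(\eps/\ell)^3,\qquad |\mathbf m_{n+1}-\mathcal L_n\mathbf m_n|\lesssim F .
\end{equation}

\subsection{The linear estimate}

\begin{proposition}\label{prop:lin}
There are $C$ and $N_0$ with the following property for $N\ge N_0$ and $\eps\le N^{-10}$. Suppose that $\delta_0=0$ and $\delta_{n+1}=\mathcal L_n\delta_n+f_n$, where $f$ is holomorphic on the strips and $|f|\le F$. Then $\delta=\xi\cdot\mathbf m+\tilde\delta$ with $|\xi|\le C$ and $|\tilde\delta|\le CE$, and $(\xi,\tilde\delta)$ depends linearly on $f$.
\end{proposition}

We first prove the Liouville theorem that is needed near a pole.

\begin{lemma}\label{lem:liou}
Let $T_1\le0$. Let $Y(Z,T)$ be holomorphic in $\Re Z<-C|T|^{1/3}$ for $T<T_1$, and suppose that
\begin{equation}\label{poleeq}
Y_T=c_3\bigl(12(Z^{-2}Y)_Z-Y_{ZZZ}\bigr),\qquad |Y|\lesssim|\Re Z|^{-1/4}\bigl(|Z|^{-9/4}+|Z|^{-13/4}\bigr).
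\end{equation}
Then $Y$ is a constant multiple of $Z^{-3}$.
\end{lemma}

\begin{proof}
Write $Y=\int_0^\infty\ee^{kZ}\hat Y(k,T)\,\dd k$ and fix $k_0>0$. Computing $\hat Y$ on the line $\Re Z=-C|T|^{1/3}-1/k$ gives $|\hat Y|\lesssim k^{3/2}\exp(Ck|T|^{1/3})$ for $k\le k_0$. The equation becomes
\begin{equation}\label{volt}
\hat Y_T=-c_3k^3\hat Y+12c_3k\int_0^k(k-l)\hat Y(l,T)\,\dd l .
\end{equation}
Therefore
\[
S:=\sup_{k\le k_0,\ T<T_1}k^{-9/2}\ee^{-c_3k^3|T|/2}\,|\hat Y_T(k,T)|<\infty .
\]
The function $\hat Y_T$ also solves \eqref{volt}. Apply Duhamel's formula from $T=-\infty$, treating the integral as a source. This gives
\[
S\le2\cdot12\int_0^1(1-l)\,l^{9/2}\,\dd l\cdot S=\tfrac{96}{143}S .
\]
So $Y_T=0$. The stationary solutions are spanned by $Z^{-3}$, $Z^2$, and $Z^4$, and only the first decays.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lin}]
At the step for which $\sigma$ is closest to $\eps^{7/10}$, require $\tilde\delta^a$ to vanish at the points $\zeta=\zeta_j-2\eps^{9/10}$, and $\tilde\delta^b$ to vanish at their conjugates. This is a diagonally dominant linear system, and it defines $\xi$.

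Suppose that the estimate fails. After normalization there is a sequence with $N\to\infty$ along which
\begin{equation}\label{contra}
|\xi|+\sup|\tilde\delta|/E=1,\qquad f=o(F).
\end{equation}
Take any sequence of points $(x_0,s_0)$ in the strips, with $s_0\in\eps\mathbb Z$, and mark the weights there by a subscript $0$. We pass to subsequences freely. Let $Y$ stand for $\delta$ if $\ell_0\gtrsim\eps^{4/5}$, or for $\tilde\delta$ once Step 7 has shown that $\xi\to0$. In both cases, by \eqref{modes}, on the regions used below
\[
|Y|\lesssim E,\qquad Y_{n+1}=\mathcal L_nY_n+o(F).
\]
We show that $Y(x_0,s_0)=o(E_0)$, in which case we call $Y$ \emph{negligible}. For $Y=\tilde\delta$ this contradicts \eqref{contra}.

We extend $Y$ by zero to $n<0$. The sum of $F$ over an $s$-interval of length $\theta D/\mu$, on which $\ell$ and $D$ keep their sizes, is $\OO((\theta+\theta^{1/4})E)$. Hence the forcing disappears from all the limits below. Where $D\gg\eps$, the expansion of Section~\ref{sec:nodal} gives
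\begin{equation}\label{lin1}
\mathcal L_nY=Y-\eps\bL(v)Y_x-\eps(\nabla\bL(v)\cdot Y)v_x+\OO\bigl((\eps/D)^2E\bigr).
\end{equation}
Suppose in addition that $\bar\lambda$ is a number with $|\lambda(v)-\bar\lambda|\lesssim\omega$. Expanding the composition of $\mathcal L_n$ with a translation to third order, and using Lemma~\ref{lem:structure}(a), we get
\begin{multline}\label{lin2}
(\mathcal L_nY)^a(x+\eps\bar\lambda)=Y^a-\eps(\lambda(v)-\bar\lambda)Y^a_x-\eps(\nabla\lambda(v)\cdot Y)v^a_x-\eps^3(\mathbf C(v)Y_{xxx})^a\\
+\OO\bigl((\eps/D)^2\mu E\bigr).
\end{multline}
Indeed, each omitted term of order two or three contains $\lambda(v)-\bar\lambda$ or a derivative of $v$. These formulae and Cauchy's estimates provide the equicontinuity needed to pass to the limits in Steps 2--8.

\smallskip
\emph{Step 1: $D_0\lesssim\eps$.} By symmetry, let $x_0$ be near the upper edge. Rescale by $\eps$. The width of the strip is $\gtrsim N\eps$, and $v$ tends to a constant $w$. So $Y/E_0$ converges to a solution of $Y_{n+1}=DP_1[w]Y_n$, $n<0$, on the half-planes $\Im X<\upsilon|n|$, with
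\[
|Y_n|\lesssim(1+\upsilon|n|-\Im X)^{-1/4}.
\]
Either $(w,\upsilon)$ is outgoing or it equals $(w_c,\nu)$. In both cases $\ee^{-\upsilon k}\mathbf M(w;k)$ has spectral radius less than $1$ for each $k>0$. Its powers therefore tend to zero, with all derivatives, on compact subsets of $(0,\infty)$.

On a horizontal line, each $Y_n$ is a distributional superposition of the modes $\ee^{-\ii kX}$ with $k\ge0$. Test its transform against a function in $C_c^\infty(0,\infty)$, and express the result through the trace of $Y_{n'}$ on $\Im X=\upsilon|n'|-1$. Letting $n'\to-\infty$ gives zero. So $Y_n$ is constant in $X$, and it vanishes by decay. Since $\mathcal L_n$ only uses values at a distance $\gtrsim\eps$ from the edge, $Y$ is negligible even if $x_0$ is arbitrarily close to the edge.

\smallskip
\emph{Step 2: transport.} Let $\eps\ll D_0\ll1$, and rescale $x$ and $s$ by $D_0$. The contribution of the term with $v_x$ in \eqref{lin1} is $\OO(D_0\omega_0/\ell_0)=o(1)$. Thus each component of the limit is constant along straight characteristics. Suppose that the backward characteristic recedes at a positive rate from every edge that remains at finite distance. Along it $D/D_0\to\infty$, and $\ell\gtrsim\ell_0$ because $\ell$ is Lipschitz and $\ell\gtrsim D$. As $W(\ell)\ell^{1/4}$ is decreasing, $E/E_0\to0$ along it, and the component is negligible.

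If $\ell_0\gtrsim1$, this applies to both components by Assumption~\ref{ass}(ii). If $\ell_0\ll1$, then $\lambda\to-\ii\nu$, and it applies to $Y^a$ whenever the upper edge is at distance $\gg D_0$. Likewise it applies to $Y^b$ whenever the lower edge is at distance $\gg D_0$.

\smallskip
\emph{Step 3: $D_0\gtrsim1$.} By \eqref{lin1}, $Y/E_0$ converges after a real translation to a solution of \eqref{Wh} linearized about a limit of translates of $w^0$. The limit is holomorphic in $x$ and vanishes at $s=0$. It is zero by uniqueness in the Cauchy--Kovalevskaya theorem \cite{N} and analytic continuation in $x$.

\smallskip
\emph{Step 4: the slow equation.} By symmetry, it remains to treat $Y^a$ when $\ell_0\ll1$, $D_0\gg\eps$, and the upper edge is within $\OO(D_0)$ of $x_0$. At such points $|\lambda(v)-x_\eps'|\lesssim\omega$. In the upper half-plane this is \eqref{speed}, and in the lower half-plane it holds because there $\sigma\lesssim D$.

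Follow a curve whose velocity $\bar\lambda$ is $x_\eps'+\OO(\omega_0)$. Let $Z$ be $-\ii$ times the displacement from this curve, scaled by $D_0$, and let $T$ be $s$, translated and scaled by $D_0/\mu_0$. By \eqref{lin2}, $Y^a/E_0$ is equicontinuous up to $(x_0,s_0)$. At all rescaled times strictly before $s_\pp$ the strip has width $\gtrsim D_0/\mu_0\gg D_0$, so $Y^b/E_0\to0$ there by Step 2. The limit $Y$ of $Y^a/E_0$ therefore solves
\begin{equation}\label{slow}
Y_T=(\mathcal VY)_Z-c_\infty Y_{ZZZ},\qquad \mathcal V=\lim\frac{\ii(\lambda(v)-\bar\lambda)}{\mu_0},\qquad c_\infty=c_3\lim\frac{(\eps/D_0)^2}{\mu_0}.
\end{equation}
If $D_0\ll\ell_0$, the term of order zero in \eqref{lin2} disappears, and $\mathcal V$ is a weak-$*$ limit depending on $T$ only. If $D_0\asymp\ell_0$, we take $\bar\lambda=x_\eps'$. Then $\mathcal B\ll\omega_0$ at the times in question, and Lemma~\ref{lem:res} gives \eqref{slow} with $\mathcal V=\lim c_1U/\mu_0$. In each case it suffices to show that $Y=0$.

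\smallskip
\emph{Step 5: $D_0\ll\ell_0$.} Take $\bar\lambda=(x_\eps-\ii c_0\sigma^2)'$, which is allowed by \eqref{geom}, and put the origin on the upper edge at time $s_0$. By subadditivity of the cube root, $Y$ is holomorphic in $\Re Z<-|T|^{1/3}$, with $|Y|\lesssim(|\Re Z|-|T|^{1/3})^{-1/4}$.

If $\ell_0\lesssim\eps^{4/5}$, then $\omega_0\ll\mu_0$, so $\mathcal V=0$ and $c_\infty=c_3$. If $\ell_0\gg\eps^{4/5}$, the points under consideration are within $o(\ell_0)$ of the line $\Im x=H(s-\Delta)$, and \eqref{margin} gives $\Re\mathcal V\le-c\lim\omega_0/\mu_0$. In both cases
\[
k\Re\mathcal V-c_\infty k^3\le-c\min(k,k^3)\qquad\text{for }k>0 .
\]
So the modes $\ee^{kZ}$ decay exponentially in time, which outweighs the factor $\exp(k|T|^{1/3})$ caused by the motion of the edge. The Fourier argument of Step 1 gives $Y=0$.

\smallskip
\emph{Step 6: $D_0\asymp\ell_0\gtrsim\eps^{4/5}$.} Use the equivalent scaling $\zeta=\ell_0Z$, $\sigma=-\ell_0^{1/2}T$. Fix $c_0'$ slightly larger than $c_0$, and let $\Gamma(T):=c_0'T^2+\Gamma_0$ with $\Gamma_0$ large. For $T<0$ and $\Re Z\le1-\Gamma(T)$, the limit is holomorphic and $|Y|\lesssim|Z|^{-3/2}$. Also $\mathcal V=-c_1\kappa\sqrt{-Z}+\OO(|Z|^{-2})$, so \eqref{focus} gives $\Re\mathcal V+|\Gamma'|\le0$ on $\Re Z=-\Gamma$. Let
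\[
I(T):=\iint_{\Re Z<-\Gamma(T)}|Y|^2\lesssim1/\Gamma(T).
\]
Because $Y$ and $\mathcal V$ are holomorphic, $2\Re(\bar Y(\mathcal VY)_Z)$ is the divergence of the plane vector field $\mathcal V|Y|^2$. By the Paley--Wiener theorem, $\Re\int\bar YY_{ZZZ}\ge0$ on each vertical line. Hence
\[
I'\le\int_{\Re Z=-\Gamma}(\Re\mathcal V+|\Gamma'|)\,|Y|^2\le0 .
\]
As $I(-\infty)=0$, we get $Y=0$, on its whole domain by analytic continuation.

\smallskip
\emph{Step 7: $\xi\to0$.} Apply Step 6 to $\delta$ with $\ell_0=\eps^{4/5}$. It gives $\eps^{-3/5}\delta^a\to0$, so
\[
\eps^{-3/5}\tilde\delta^a\to-2L\sum_j(\lim\xi_j)(Z-\tau_j/\alpha)^{-3}.
\]
At $Z=\tau_j/\alpha-d$ with $d$ small and $|T|=(d/4)^3$, the bound $|\tilde\delta|\le E$ makes this limit $\OO(d^{-5/2})$. Letting $d\to0$ gives $\xi_j\to0$. The parameters of $\psi^*$ are treated symmetrically. From now on $Y=\tilde\delta$, to which Steps 1--6 apply.

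\smallskip
\emph{Step 8: $D_0\asymp\ell_0\ll\eps^{4/5}$.} Let $\zeta_j$ be the nearest pole, and scale by $\zeta-\zeta_j=\ell_0Z$, $\sigma=-\eps^{-2}\ell_0^3T$. Since $c_1L=12c_3$, equation \eqref{slow} becomes that of \eqref{poleeq} on $\Re Z<-|T|^{1/3}$, and \eqref{weights} gives the bound in \eqref{poleeq} on $\Re Z<-2|T|^{1/3}$. By Lemma~\ref{lem:liou}, $Y=AZ^{-3}$ for a constant $A$.

If $\ell_0\ll\eps^{9/10}$, then $Y=\OO(|Z|^{-7/2})$ as $Z\to-\infty$, so $A=0$. Otherwise $N\eps\ll\eps^{-2}\ell_0^3$, and the limit exists for all $T<0$. If $\ell_0\gg\eps^{9/10}$, then $Y=\OO(|Z|^{-5/2})$ along $Z=-2|T|^{1/3}\to0$, so $A=0$. If $\ell_0\asymp\eps^{9/10}$, then $A=0$ by the condition that defines $\xi$. This exhausts all cases.
\end{proof}

\subsection{Error analysis}

Seek the solution of \eqref{rec} as $w_n=v_n+\delta_n$. Then $\delta_0=0$ and
\[
\delta_{n+1}=\mathcal L_n\delta_n+(P_\eps[v_n]-v_{n+1})+\mathcal Q_n(\delta_n),\qquad
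\mathcal Q_n(\delta):=P_\eps[v_n+\delta]-P_\eps[v_n]-\mathcal L_n\delta .
\]
The second Fr\'echet derivative of $P_\eps$ is bounded and vanishes at $\eps=0$. It is therefore $\OO(\eps/D)$ with respect to local supremum norms. Give the pairs $(\xi,\tilde\delta)$ the norm $|\xi|+\sup|\tilde\delta|/E$. The inequalities $W\lesssim(\eps/\ell)^2\omega^{1/2}$ and $W\ge(\eps/\ell)^{7/2}$ imply
\begin{equation}\label{nonlin}
E+\Bigl(\frac\eps\ell\Bigr)^3\lesssim\frac\eps\ell\,\mu,\qquad
\frac\eps D\Bigl(E+\Bigl(\frac\eps\ell\Bigr)^3\Bigr)^2\lesssim\Bigl(\frac\eps\ell\Bigr)^{1/2}F\lesssim N^{-1/6}F .
\end{equation}
Thus on any fixed ball $\mathcal Q$ is defined for large $N$, and its Lipschitz constant into the norm $\sup|f|/F$ is $\OO(N^{-1/6})$. We now fix $N$ large. Lemma~\ref{lem:res}, Proposition~\ref{prop:lin}, and the contraction principle show that for all small $\eps$ the recursion \eqref{rec} is defined while $\sigma\ge N\eps$, and that
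\begin{equation}\label{final}
w_n=v_n+\xi\cdot\mathbf m_n+\OO(E),\qquad \xi=\OO(1).
\end{equation}
By Lemma~\ref{lem:map} and induction, the $w_n$ are the nodal data of the solution of the Cauchy problem.

\subsection{Asymptotic formul\ae}

For $s\le s_1<s_c$, \eqref{final} gives $w_n=w^0+\OO(\eps^2)$ near the real axis. By Lemma~\ref{lem:structure}(c), the second equation of \eqref{rec} is then the trapezoidal rule for \eqref{time} up to $\OO(\eps^3)$ per step, so $t_n=t+\OO(\eps^2)$. Continuous dependence on the data over one half-period gives the first claim of Theorem~\ref{thm1}.

Now let $x=\OO(\eps^{4/5})$ be real. Then $\ell\asymp D\asymp\sigma$ as long as $\sigma\gtrsim\eps^{4/5}$. If $x$ is within $\OO(\eps)$ of one of the real points $x_j:=x_\eps(s_\pp)+\ii\zeta_j$, this holds for all $\sigma\ge N\eps$. In either case \eqref{final} and Lemma~\ref{lem:local} show that, where $\chi=1$,
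\[
p\sech\beta\big|_{w_n}=\langle t_s\rangle+\nu\Re\psi+\OO\bigl(W(\sigma)+\eps^3\sigma^{-3}\bigr)
=\partial_s\Bigl(\langle t\rangle+\Re\int_{-\infty}^\zeta\psi\Bigr)+\OO\bigl(W(\sigma)+\eps^3\sigma^{-3}\bigr).
\]
Here $\psi$ is taken at $\xi=0$. We have used $\dd p/\dd q=\nu$ and $\tilde\omega|\psi|\lesssim W$, and the fact that commuting $\langle\cdot\rangle$ with a smooth function of $w^0$ costs $\OO(\Delta^3/r^2)=\OO(W)$. The errors of Lemma~\ref{lem:structure}(c) and of the trapezoidal rule are $\OO(\omega\eps^2/\sigma^2)=\OO(W)$ as well.

By \eqref{loc2} and \eqref{time}, $t=p(s-s_c)+\Re\int_0^zU_0+\OO(|z|^2)$. Moreover
\[
\Bigl\langle\int_0^\zeta U_0\Bigr\rangle+\int_{-\infty}^\zeta\psi=L\alpha\eps^{6/5}h(\eps^{-4/5}\alpha\zeta),
\]
since both sides have derivative $U$ and their difference tends to zero as $\zeta\to-\infty$. For $\sigma\lesssim\eps^{4/5}$ we have $\zeta=z+\OO(\eps^{6/5})$, and summation over $n$ gives
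\begin{equation}\label{phase}
t_n(x)=p(n\eps-s_c)+L\eps^{6/5}\Re\{\alpha h(\eps^{-4/5}\alpha\zeta)\}+\OO\bigl(\sigma W(\sigma)+\eps^3\sigma^{-2}\bigr).
\end{equation}

In the region of Theorem~\ref{thm1} we have $\sigma\asymp\eps^{4/5}$. The error in \eqref{phase} is then $\OO(\eps^{7/5})$, and $\zeta=\rho t_n-\ii x+\OO(\eps^{6/5})$. By \eqref{loc2} and \eqref{final}, $a_n=a_c+U(\zeta)+\OO(\eps^{3/5})$, which is \eqref{main2}. In the variables $x/\eps$ and $t/\eps$, the position of the nearest nodal curve and the data on it thus agree locally, up to $\OO(\eps^{2/5})$, with those of the wave train in \eqref{main1} with $\tau$ frozen. Continuous dependence gives \eqref{main1}. \qed

\section{Proofs of Theorems \ref{thm2} and \ref{thm3}}\label{sec:two}

\subsection{Construction and uniqueness of the defects}

We repeat Section~\ref{sec:one} with the tritronqu\'ee profile replaced by a single double pole. Set $\eps=1$ and $w_c=(q(g),q(g))$. Take $\sigma,\zeta,\zeta^*$ and the strips as in Definition~\ref{def:defect}, with $\sigma\ge N$, so that $x_\eps=\ii\nu\sigma$ and $c_0=0$. Put
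\[
\ell:=\min(|\zeta|,|\zeta^*|),\qquad \omega=\tilde\omega:=\ell^{-2},\qquad v:=(1+\mathbf K\partial_X^2)\bigl(w_c+L(\zeta^{-2},\zeta^{*-2})\bigr).
\]
Define $D,\mu,E,F$ as before, with $W=\ell^{-7/2}$ or $W=\ell^{-13/4}$. The relations $D\lesssim\ell$, $\ell\gtrsim N^{1/3}$, and $\sigma\lesssim\ell/\omega$ still hold. The computation of Appendix~\ref{app:res}, with $w^0\equiv w_c$ and $\kappa=0$, gives Lemma~\ref{lem:res} with $U=L\zeta^{-2}$ and $\mathcal B=\ell^{-4}+(\ell+\sigma)^{-2}$.

For large $N$, uniformly in $\Omega$, every sequence $\delta_n$ with $\sup|\delta|/E<\infty$ satisfies
\begin{equation}\label{ancient}
\sup|\delta|/E\le C\sup|\delta_{n+1}-\mathcal L_n\delta_n|/F .
\end{equation}
To see this, argue by contradiction as in Proposition~\ref{prop:lin}, without translation modes. Now $v\to w_c$ and $\omega\to0$ uniformly. If $D_0$ is bounded, Step 1 applies. If $D_0\to\infty$, Steps 2 and 4 lead to \eqref{slow}. For $D_0\ll\ell_0$, Step 5 applies with $\mathcal V=0$ and $c_\infty=c_3$. For $D_0\asymp\ell_0$, Lemma~\ref{lem:liou} gives $Y=AZ^{-3}$, and $A=0$ because $W$ decays faster than $\ell^{-3}$. No other case occurs.

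\emph{Existence.} Take $W=\ell^{-7/2}$. Given $|f|\le F$, solve the linear recursion with zero data from a step $n_0$ and let $n_0\to-\infty$. By \eqref{ancient} and Montel's theorem this defines a bounded solution operator. Estimate \eqref{nonlin} and the contraction principle give a solution $w_n=v_n+\OO(E)$ of $w_{n+1}=P_1[w_n]$. It is real by uniqueness of the fixed point, and it satisfies \eqref{defect} because $E\le\ell^{-13/4}$.

By Lemma~\ref{lem:structure}(c), $\Pi_1[w_n]$ is the increment of $-p\sigma-L\Re(1/\zeta)$, up to $\OO(\sigma^{-13/4})$ on the real axis. There is thus exactly one choice of time origin for which $\Theta_n(0)+p\sigma\to0$, and then
\[
\Theta_n(X)=-p\sigma-L\Re(1/\zeta)+\OO(\sigma^{-9/4}).
\]
Let $(-1)^n\mathcal U$ be the global solution of \eqref{KG1} with nodal data $w_n$ on the $n$th curve. By Lemma~\ref{lem:map}, $\mathcal U$ does not depend on $n$. It is a defect, and \eqref{far} follows by continuous dependence.

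\emph{Uniqueness.} The data $w_n$ and $w_n'$ of two defects satisfy the recursion on the real axis, and hence on the strips. Take $W=\ell^{-13/4}$. By \eqref{defect}, $\delta:=w-w'$ has $\sup|\delta|/E<\infty$. Both $w-v$ and $w'-v$ are $\OO(\ell^{-13/4})=\OO(\mu/\ell)$, so
\[
|\delta_{n+1}-\mathcal L_n\delta_n|\lesssim N^{-1/3}F\sup|\delta|/E .
\]
For large $N$, \eqref{ancient} gives $\delta=0$, and the two defects coincide.

Uniqueness implies the change of sign under $\Omega\mapsto\Omega+1$. Since all bounds are uniform in $\Omega$, a limit of the constructed defects is a defect, and uniqueness also gives continuity in $\Omega$. This proves Theorem~\ref{thm2}. \qed

\subsection{Convergence near a leading pole}

With $\xi_j$ from \eqref{final}, put
\[
x_\pp:=x_j-\eps\Im\xi_j,\qquad \Omega_\eps:=\frac{s_\pp}\eps+\frac{\Re\xi_j}{\nu},\qquad t_\pp:=p(\eps\Omega_\eps-s_c).
\]
Since $z(x_j,s_\pp)=\zeta_j+\OO(\eps^{6/5})$ and $\xi_j=\OO(1)$, the point $(x_\pp,t_\pp)$ has the location stated in Theorem~\ref{thm3}. For $x=x_\pp+\eps X$, with $X$ and $\Omega_\eps-n$ bounded,
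\[
\eps^{-1}(\zeta-\zeta_j)-\xi_j=-\nu(\Omega_\eps-n)-\ii X+o(1).
\]
At such points $v^a=a_c+L\eps^2(\zeta-\zeta_j)^{-2}+\OO((\eps/\ell)^4)+o(1)$. Adding $\xi\cdot\mathbf m$ shifts this pole by $\eps\xi_j$, with errors of the same form. Also $E\le(\eps/\ell)^{13/4}+o(1)$. The second component of $w_n$ is determined from the first by reality.

Take any sequence $\eps\to0$, and a subsequence on which $\Omega_\eps\to\Omega$ modulo $2$. Shift $n$ by even integers accordingly. By \eqref{final} and Montel's theorem, the rescaled $w_n$ converge along a further subsequence. For large $\Omega-n$ the limiting strips contain those of Definition~\ref{def:defect}, and the limits satisfy \eqref{defect} and the recursion. By \eqref{phase},
\[
\eps^{-1}(t_n(x_\pp)-t_\pp)=-p(\Omega_\eps-n)+\OO\bigl((\Omega_\eps-n)^{-1}\bigr)+o(1).
\]
So the limiting curves and data are those of a defect, which is $\mathcal U(\cdot\,;g_c,\Omega)$ by Theorem~\ref{thm2}.

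The rescaled solutions of \eqref{KG1} thus have Cauchy data, on a convergent family of spacelike curves, that converge locally with all derivatives. Because $V$ is bounded below, the energy identity on light cones bounds these solutions on compact sets. Gronwall's inequality then gives locally uniform convergence to $\mathcal U(\cdot\,;g_c,\Omega)$ on $\mathbb R^2$. Since $\mathcal U$ is continuous and $2$-periodic in $\Omega$ and the sequence was arbitrary, Theorem~\ref{thm3} follows. \qed

\appendix

\section{Proof of Lemma \ref{lem:res}}\label{app:res}

Where $\ell\gtrsim1$ we have $v^\xi=w^0+\OO(\eps^2)$ with all derivatives, and Lemma~\ref{lem:structure}(b) bounds the residual by $\OO(\eps^3)=\OO(F)$. By symmetry it remains to consider a point $(x_0,s_0)$ with $\ell$ small and $\Im x_0\ge0$. There $\chi=1$, and the lower poles are at distance $\asymp\ell+\sigma$. We claim that
\begin{equation}\label{claim}
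|v^\xi_{n+1}-P_\eps[v_n^\xi]|\lesssim(\eps/\ell)^3\mathcal B .
\end{equation}
This suffices. Indeed, \eqref{weights} gives
\[
(\eps/\ell)^2\tilde\omega\lesssim W,\qquad \eps^2r\ell^{-5/2}\lesssim W\omega^{1/2},\qquad (\eps/\ell)^4\le W\omega^{1/4}.
\]
The three terms of $(\eps/\ell)^3\mathcal B$ are therefore $\OO(\eps W(\omega/\ell)^{1-\theta}\sigma^{-\theta})$ with $\theta=0,\frac12,\frac34$. Each is $\OO(F)$ because $\sigma\lesssim\ell/\omega$.

Replace $x_\eps$ by its tangent line at $s_0$. As $x_\eps''=\OO((\sigma+\Delta)^{-1/2})$, this changes $v^\xi(\cdot,s_0+\eps)$ by $\OO((\eps/\ell)^3\eps(\sigma+\Delta)^{-1/2})$, which is allowed in \eqref{claim}. Now $\hat v$ is holomorphic on a bidisk of radius $c\ell$, and $\langle w^0\rangle$ on one of radius $cr$. Write $w_*:=w_*(s_0-\Delta)$ and $\lambda_*:=\lambda(w_*)=x_\eps'$. Lemma~\ref{lem:local} and \eqref{geom} give
\begin{equation}\label{delay}
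w^0(x,s-\Delta')=w_*+(U_0(\zeta-\nu\Delta'),0)+\OO(e),\qquad e:=\frac r{\sqrt{r+\sigma}}+r^{3/4}\lesssim\mathcal B .
\end{equation}
This holds for $\Delta'=\Delta,2\Delta,3\Delta$, and for all complex $|\Delta'|\le cr$ when $r/\Delta$ is large. We also have
\begin{equation}\label{aux}
|\psi^*|\lesssim\eps^2(\ell+\sigma)^{-2},\qquad \nabla\lambda=\nabla\lambda(w_c)+\OO(\tilde\omega)
\end{equation}
at the states involved. These estimates and Cauchy's estimate give \eqref{speed} and the formula for $\partial_\zeta v^a$.

Let $\hat R:=\hat v_s+\bL(\hat v)\hat v_x+\eps^2\mathbf C_{\mathrm d}\hat v_{xxx}$, where $\mathbf C_{\mathrm d}$ is the diagonal part of $\mathbf C(w_c)$. Each delayed copy of $w^0$ solves \eqref{Wh}, and $\partial_\zeta=\ii\partial_x$. Hence
\[
\hat R^a=\bigl[\lambda(\langle w^0\rangle)\langle a^0\rangle_x-\langle\lambda(w^0)a^0_x\rangle\bigr]
+\bigl(\lambda(\hat v)-\lambda(\langle w^0\rangle)\bigr)\langle a^0\rangle_x+\bigl(\lambda(\hat v)-\lambda_*\bigr)\psi_x+c_3\eps^2\partial_\zeta^3\hat v^a .
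\]
In this expression we drop the error in \eqref{delay}, drop $\psi^*$, and replace $\lambda(w)$ by $\lambda_*-\ii c_1(a-a_*)$. The bracket changes by $\OO(er^{-1/2})$. When $r/\Delta$ is large, both versions of the bracket are holomorphic in the step $\Delta$ on a disk of radius $cr$ and vanish to third order at its center. By the Schwarz lemma, the change is in all cases $\OO((\Delta/r)^3er^{-1/2})=\OO(\eps^2e/r^3)$. By \eqref{delay} and \eqref{aux}, the other three terms change by at most constant multiples of
\[
\frac{\eps^2}{\ell^2}\Bigl(\frac{\tilde\omega}{r^{1/2}}+\frac er\Bigr)+\frac{\eps^2}{(\ell+\sigma)^2r^{1/2}},\qquad \frac{\eps^2\mathcal B}{\ell^3},\qquad \frac{\eps^2e}{r^3},
\]
respectively. All these quantities are $\OO(\eps^2\mathcal B/\ell^3)$.

With $U^\xi:=\psi+\langle U_0\rangle$, what remains is
\[
-c_1U^\xi\partial_\zeta U^\xi+c_3\eps^2\partial_\zeta^3U^\xi-\tfrac12c_1\kappa^2 .
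\]
For $\xi=0$ it vanishes by \eqref{profile}. For general $\xi$ it is $\OO(\eps^3r^{1/2}/\ell^4)=\OO(\eps^2\omega\tilde\omega/\ell^3)$. For $\ell\gtrsim\eps^{4/5}$ this follows from $U^\xi-U=\OO(\eps^3/\ell^3)$. Near a pole we also use that every translate of $L\eps^2\zeta^{-2}$ solves $c_1ff'=c_3\eps^2f'''$, and that the regular part of $U$ is $\OO(\eps^{2/5})$.

The component $\hat R^b$ consists of the analogous four terms, and no further cancellation is needed. By \eqref{delay}, $b^0_x=\OO(e/r)$. The four terms are thus bounded by multiples of
\[
\frac{\eps^2e}{r^3},\qquad \frac{\eps^2e}{\ell^2r},\qquad \frac{\eps^2(\omega+\sigma^{1/2})}{(\ell+\sigma)^3},\qquad \frac{\eps^2e}{r^3}+\frac{\eps^4}{(\ell+\sigma)^5}.
\]
Altogether, $\hat R=\OO(\eps^2\mathcal B/\ell^3)$.

Finally, $\hat v_s=-\bL(w_c)\hat v_x+\OO(\omega\tilde\omega/\ell)+\hat R$. So replacing $\hat v$ by $(1+\eps^2\mathbf K\partial_x^2)\hat v$ adds $\eps^2[\bL(w_c),\mathbf K]\hat v_{xxx}+\OO(\eps^2\mathcal B/\ell^3)$ to $\hat v_s+\bL(\hat v)\hat v_x$. This cancels the off-diagonal part of $\eps^2\mathbf C(w_c)\hat v_{xxx}$. Lemma~\ref{lem:structure}(b), with $B=\omega$ and $\tilde B=\tilde\omega$, now gives \eqref{claim}. \qed

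\section{Proof of Proposition \ref{prop:ex}}\label{app:ex}

\subsection{Regular amplitudes}

Openness follows from the expansion of $\gamma$ for small $k$, from continuity on compact sets of $k$, and from $\Re\gamma=\OO(1/k)$ for large $k$.

For $V=1-\cos u$ put $m=g^2/4$ and $\mathbb B:=\mathbb E(m)-(1-m)\mathbb K(m)$, where $\mathbb K$ and $\mathbb E$ are the complete elliptic integrals. Then $0<\mathbb B<m\mathbb K$ and
\[
p=2\mathbb K,\quad J=8\mathbb B,\quad \nu=\frac{2\mathbb B}{\sqrt{m(1-m)}},\quad q=\arcsin\sqrt m,\quad
\frac{\dd\nu}{\dd q}=2\mathbb K-\frac{2\mathbb B(1-2m)}{m(1-m)}>0 .
\]
Equation \eqref{Hill} is the Lam\'e equation $f''+(k^2+1-2m\operatorname{sn}^2)f=0$. Hermite's solution \cite[Ch.~23]{WW} gives $\Re\gamma=0$ for $k^2\ge m$, while for $0<k^2<m$
\[
\gamma>0,\qquad \gamma'(k)=\frac{2(\mathbb B-\mathbb Kk^2)}{\sqrt{(m-k^2)(1-m+k^2)}} .
\]
Since $\mathbb B<m\mathbb K$, the logarithmic derivative of $\gamma'$ with respect to $k^2$ is negative as long as $\gamma'>0$. Hence $c_3>0$ and $\gamma<\nu k$. Expanding at $k=0$ gives $3c_3=c_1/\sqrt{m(1-m)}$.

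Now let $V''(0)>0>V''''(0)$, and scale so that $V''(0)=1$. As $g\to0$ we have $p=\pi(1+cg^2+\OO(g^4))$ with $c>0$, and $J\sim\pi g^2/2$. So $\nu\asymp g$ and $\dd\nu/\dd q\to\pi/2$. The function $\cosh\gamma$ is analytic in $(k^2,g)$ and equals $-\cos(\pi\sqrt{1+k^2})$ at $g=0$. Therefore
\[
\cosh\gamma=1+\tfrac12\nu^2k^2-\bigl(\tfrac18\pi^2+o(1)\bigr)k^4\qquad\text{as }(k,g)\to0 .
\]
This gives $c_3>0$, and $|\Re\gamma|<\nu k$ on a fixed interval $(0,k_0]$. For $k\ge k_0$, Gronwall's inequality gives $|\Re\gamma|=\OO(g^2)<\nu k$.

\subsection{The Whitham solution}

Here constants are evaluated at $g_0$, and $o(\cdot)$ refers to $\eta\to0$. At the state $(q_0,q_0)$, where $q_0=q(g_0)$, we have $\nabla\lambda=-\ii(c_1,c_2)$ with $c_2=c_1-p$. The condition $\dd\nu/\dd q>0$ gives $c_1>|c_2|$. Put $R:=\sqrt{c_1/\nu}$. We treat all nodal data with
\begin{equation}\label{class}
a(x,0)=q_0+f(x),\qquad f(x)=\frac{\eta^2}{1+\ii x}+\frac{\eta^2}{1-\ii x}+o(\eta)\quad\text{on }|\Im x|<1-\tfrac12R\eta,
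\end{equation}
and $b(x,0)=q_0+f^*(x)$, where $f^*$ is the Schwarz reflection of $f$. The catastrophe found below has $\beta=o(\eta)$. A boost of that size turns the pure impulse data of the proposition into data of the form \eqref{class}, and it carries the catastrophe along. So it is enough to verify the conditions of Assumption~\ref{ass} for the class \eqref{class}.

Use the feet $x_1,x_2$ of the characteristics as coordinates, so that $a=q_0+f(x_1)$ and $b=q_0+f^*(x_2)$. We must solve $\partial_2x=\lambda\partial_2s$ and $\partial_1x=\lambda^*\partial_1s$, with $x=x_1$ and $s=0$ on the diagonal. Cross-differentiation gives
\[
(\lambda-\lambda^*)\partial_1\partial_2s=\partial_2\lambda^*\,\partial_1s-\partial_1\lambda\,\partial_2s .
\]
The coefficients are bounded on the convex set $|\Im x_i|<1-\frac23R\eta$, $|x_1-x_2|<3$. Picard iteration along segments gives a holomorphic solution there with bounded $\partial_1s$ and $\partial_2s$. Along these segments $\int(|f|+|f^*|)=o(\eta)$. Integrating the two characteristic equations yields
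\begin{equation}\label{feet}
x=x_1-\ii(\nu+c_1f(x_1))s+o(\eta),\qquad x=x_2+\ii(\nu+c_1f^*(x_2))s+o(\eta),
\end{equation}
with remainders holomorphic in $(x_1,x_2)$. Being linear in $(x,s)$, these equations are equivalent to $(x,s)=(x,s)(x_1,x_2)$. Put
\[
A=\frac{1+\ii x_1}\eta,\quad A^*=\frac{1-\ii x_2}\eta,\quad Z=\frac{1+\ii x-\nu s}\eta,\quad Z^*=\frac{1-\ii x-\nu s}\eta .
\]
For $\Im x\ge0$ and $\Re Z\ge\frac34R$ we have $\Re(1-\ii x_1)\gtrsim1$ and $\Re(1+\ii x_2)\ge\nu s+\frac7{10}R\eta$. Thus \eqref{feet} becomes
\begin{equation}\label{jouk}
Z=A+\frac{c_1s}A+o(1),\qquad Z^*=A^*+\frac{c_1s}{A^*}+o(1).
\end{equation}
The unperturbed solution is $\mathcal A(Z)=\frac12(Z+\sqrt{Z^2-4c_1s})$. Since $\Re Z\le\Re\mathcal A+c_1s/\Re\mathcal A$ and $\Re\mathcal A\ge\frac12\Re Z$, it satisfies
\begin{equation}\label{mono}
\Re\mathcal A(Z)\ge\mathcal A(Z_0)\qquad\text{whenever }\Re Z\ge Z_0\ge2\sqrt{c_1s}.
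\end{equation}

For bounded $A$ and $A^*$, adding the equations \eqref{jouk} gives
\[
2(1-\nu s)/\eta=A+R^2/A+A^*+R^2/A^*+o(1).
\]
So $s$ has a unique critical point near $A=A^*=R$, and it is nondegenerate. It is real by symmetry. Near it $(a,b)=(q_0,q_0)+\eta(1/A,1/A^*)+o(\eta)$ are coordinates. It is a simple catastrophe, with $s_c=1/\nu+\OO(\eta)$, $\beta=o(\eta)$, and regular amplitude $g_0+\OO(\eta)$.

Let $s_1:=3/(4\nu)$. For $s_1\le s\le s_c$ and $\Im x\ge0$ we solve \eqref{jouk} near the unperturbed solution, in three overlapping regions. Away from $Z=2\sqrt{c_1s}$ we use the implicit function theorem. Near the catastrophe we use the construction in Lemma~\ref{lem:local}, which is uniform in $\eta$ in the scaled variables. In the remaining region we eliminate $A^*$ and invert a square root, as in that lemma. By local uniqueness these solutions agree. They define $w^0$ for $|\Im x|<\Im x_*(s)$, where the branch point $x_*(s)$ is at $Z=2\sqrt{c_1s}+o(1)$.

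Put $d:=\ii(x-x_*)/\eta$, $\theta:=2\Im x_*/\eta$, and $S(d):=1/\mathcal A(2\sqrt{c_1s}+d)$. In each of the three regions the construction gives, uniformly for $0\le\Re d\le\theta/2$,
\begin{equation}\label{ab}
\eta^{-1}(w_*-w^0)=\bigl(S(0)-S(d),\ S(\theta)-S(\theta-d)\bigr)+o\bigl(\min(1,|d|^{1/2})\bigr).
\end{equation}
(As $d,\theta\to0$, use \eqref{loc1} if $|d|\ll\theta$ and \eqref{loc2} otherwise.)

\subsection{The strips}

The function $1/\mathcal A$ is the Stieltjes transform of a semicircle law. Hence $S(d)=\int_0^\infty\ee^{-kd}\,\dd\mathfrak m(k)$ with $\mathfrak m\ge0$, and $\Re(S(0)-S(d))\gtrsim\min(1,|d|^{1/2})$ for $\Re d\ge0$. The elementary inequality
\[
|\ee^{-k\Re d}-\cos(k\Im d)|\le1-\ee^{-k\Re d}\cos(k\Im d)
\]
shows that $|\Re(S(\theta)-S(\theta-d))|\le\Re(S(0)-S(d))$. Since $c_1>|c_2|$, \eqref{ab} gives
\[
\Im\bigl(\lambda(w^0)-\lambda(w_*)\bigr)\ge c\eta\min(1,|d|^{1/2}).
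\]
On $[s_1,s_c]$ take $H:=\Im x_*-c'\eta(s_c-s)^2$, with $c'>0$ small and independent of $\eta$. On the upper edge $|d|\ge c'(s_c-s)^2$, so $\Im\lambda-H'\ge\frac12c\eta\min(1,|d|^{1/2})$ there. This includes \eqref{margin}.

On $[0,s_1]$ take
\[
H=1-\nu s-\eta\Bigl(A_0(s)+\frac{c_1s}{A_0(s)}\Bigr)+o(\eta),
\]
where the last term is a linear function that makes $H$ of class $C^1$. The matching prescribes $A_0(s_1)>\sqrt{c_1s_1}$ and a value of $A_0'(s_1)$, which is positive for small $c'$. Choose $A_0$ with these end values such that $A_0>\sqrt{c_1s_1}>\frac34R$ and $A_0'>0$ throughout, with $A_0'(0)$ large. By \eqref{mono}, the implicit function theorem solves \eqref{jouk} in this part of the strip, and on its upper edge
\[
\Im\lambda-H'\ge\eta A_0'\Bigl(1-\frac{c_1s}{A_0^2}\Bigr)-|c_2f^*(x_2)|-o(\eta),\qquad |f^*(x_2)|\le\frac{C\eta^2}{s+\eta}+o(\eta).
\]
Here $C$ does not depend on $A_0$, so the right-hand side is at least $c\eta$.

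It remains to check the other inequalities of Definition~\ref{def:out}. All pairs $(w^0,-H')$ are within $\OO(\eta)$ of $((q_0,q_0),\nu)$, which gives those for $\lambda^*$ and $p\ee^{\pm\beta}$. The inequality for the multipliers holds for small $k$ because $c_3>0$ and $\Im\lambda>H'$. It holds on compact sets of $k$ because $g_0$ is regular. It holds for large $k$ because Lemma~\ref{lem:map}, with $K'\subset\{|\Im X|<\nu/2\}$, gives $\|\mathbf M\|\lesssim\ee^{\nu k/2}$. For fixed $\eta$, all margins and all applications of the implicit function theorem are uniform outside a neighborhood of the catastrophe. This gives (i) and (ii) of Assumption~\ref{ass}. \qed

\end{document}
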